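\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Tg}{T_{\rm gel}}

\begin{document}

\title{Brownian Spheres, Gelation and the Range of Validity\\ of the Smoluchowski Equation}
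\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
We study Brownian particles in dimension $d\ge3$ whose radii and diffusion coefficients depend on their masses, and which coagulate either on contact or at a finite rate when close. We derive Smoluchowski's coagulation--diffusion equation as their kinetic limit, for all time, whenever the radius satisfies $r(m)^{d-2}=o(m)$. The diffusion coefficient and the coagulation propensity are arbitrary positive continuous functions, and the initial density need only have finite number and mass. This removes the structural hypotheses from a theorem of Yaghouti, Rezakhanlou and Hammond. For $r(m)=m^\chi$ the range $\chi<1/(d-2)$ is exact. The conclusion can fail at the endpoint, and beyond it mass is lost instantly for every initial density, as had been conjectured. Under a further condition, which Smoluchowski's own model satisfies, the limit is unique.

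\section{Introduction}

A kinetic equation is a prediction about a large system of particles, and one would like to know for which systems the prediction is correct. Smoluchowski \cite{Sm} considered spheres that diffuse in a fluid and merge when they touch. If $f_m(x,t)$ is the density of particles of mass $m$, his equation, with spatial dependence retained, is
\begin{equation}\label{smol}
\frac{\partial f_m}{\partial t}=D(m)\Delta f_m+\frac12\int_0^m\beta(n,m-n)f_nf_{m-n}\,dn-f_m\int_0^\infty\beta(m,n)f_n\,dn .
\end{equation}
In his model $d=3$, a particle of mass $m$ has radius $r(m)=m^{1/3}$ and diffusion coefficient $D(m)=m^{-1/3}$, and $\beta(m,n)=4\pi(D(m)+D(n))(r(m)+r(n))$.

Lang and Nguyen \cite{LN} derived the equation when $D$ and $r$ are constant, and Sznitman \cite{Sz} treated annihilating spheres. Hammond and Rezakhanlou \cite{HR1,HR2} allowed $D$ to depend on an integer mass, for particles that coagulate at a finite rate governed by a propensity $\alpha(m,n)$; see also \cite{R1} and the survey \cite{H}. Norris \cite{N1} gave the outline of a derivation for particles obeying Einstein's diffusion law. We know of no complete version of that argument.

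The result closest to ours is Theorem 1.1 of Yaghouti, Rezakhanlou and Hammond \cite{YRH}. It shows, for real masses and constant radius, that limit points of the empirical measures solve \eqref{smol}. It assumes that $D$ and $\alpha$ are bounded, that $\phi$ and $\phi D$ are non-increasing for some uniformly positive $\phi$, and that $\alpha(n,m)\le C_LmD(m)^{d/2}\phi(m)^{d-1}$ for $n\le L$. It also assumes that three Riesz potentials of the initial density are locally bounded and that its Newtonian energy is finite. A remark in \cite{YRH} says that the method extends to radii $m^\chi$ with $\chi<1/(d-2)$, and predicts that for larger $\chi$ the limit does not conserve mass, at least for large data. Rezakhanlou \cite{R2} conjectured that gelation is then instantaneous.

The purpose of this article is to remove these assumptions, to include coagulation on contact, and to prove the conjecture.

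The assumptions of \cite{YRH} serve a correlation bound that controls all particles at once. We control only clusters made of boundedly many well-behaved initial particles. Correlation bounds for these hold whatever the coefficients. They show that \eqref{smol} can fail only if such clusters are absorbed by very large ones at a macroscopic rate. That question is settled by the Newtonian potential of the mass. Seen from a moving particle, this potential is essentially a supermartingale, and it drops by about $n/r(m+n)^{d-2}$ when a particle of mass $m$ absorbs one of mass $n$. The same observation leads to mass conservation, to gelation and to uniqueness.

Several ingredients have a history. Comparison of a cluster with a copy that evolves in isolation is in the spirit of \cite{Sz,N1}. Induction on the number of constituents is the analogue of the induction on integer mass in \cite{HR1,LM}. Norris \cite{N2} works with general particle types and with additive quantities other than mass. Our two-particle estimate is a variant of Spitzer's \cite{Sp}. The potential of the mass appears in \cite{HR3} and in Lemma 6.1 of \cite{YRH}, and our bound \eqref{dual} is a form of the duality estimate of \cite{CDF}. The weighted $L^1$ inequality \eqref{kato} is the usual starting point of uniqueness proofs for coagulation equations. Without space, instantaneous gelation for superlinear kernels was proved in \cite{CdC}.

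We now describe the model. Let $d\ge3$. Let $D,r:(0,\infty)\to(0,\infty)$ be continuous, with $r$ non-decreasing, and write $\ell=\ell(m,n)=r(m)+r(n)$. Between coagulations the particles move independently, one of mass $m$ having generator $D(m)\Delta$. There are two versions of the interaction of a pair $(x,m)$, $(x',n)$.
\begin{itemize}
\item In the {\em hard} model the pair coagulates as soon as $|x-x'|\le\e\ell$. If several pairs qualify at once, as may happen at time zero or just after a merger, they are treated one at a time in an order fixed in advance.
\item In the {\em soft} model the pair coagulates at rate $\alpha(m,n)(\e\ell)^{-2}V\big((x-x')/\e\ell\big)$. Here $\alpha$ is positive, symmetric and continuous, and $V\ge0$ is even, continuous and supported in the unit ball, with $\int V=1$.
\end{itemize}
The new particle has mass $m+n$. We allow either of two placement rules. It appears at the centre of mass of the pair, or, as in \cite{YRH}, it appears at $x$ with probability $m/(m+n)$ and at $x'$ otherwise. Our rates refer to unordered pairs. This explains the factors of two by which our formulas differ from those of \cite{YRH}.

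Let $\nu$ be a probability measure on $(0,\infty)$, and let $h:\R^d\times(0,\infty)\to[0,\infty)$ be measurable. Put
\[
Z=\iint h\,dx\,\nu(dm),\qquad \fm=\iint m\,h\,dx\,\nu(dm).
\]
We always assume $0<Z<\infty$. Integrable densities with respect to Lebesgue or counting measure in the mass can be written in this form. Initially there are $N$ independent particles with law $Z^{-1}h\,dx\,d\nu$. The number $N$ may be random, independent of everything else, and $\e^{d-2}N\to Z$ in probability. Changing the model on an event of vanishing probability, we assume $\e^{d-2}N\le2Z$.

The empirical measure is
\[
g^\e_t=\e^{d-2}\sum_i\delta_{(x_i(t),m_i(t))}.
\]
It lies in the compact metric space of measures on $\R^d\times(0,\infty)$ of total mass at most $2Z$, with the vague topology. Let $\cX$ be the space of measurable paths in this space, with convergence in measure on bounded time intervals. This is stronger than vague convergence of $g_t\,dt$. We write $\cP^\e$ for the law of $g^\e$ on $\cX$. The family $\cP^\e$ is always tight (Section \ref{sdens}).

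For $a>0$ let $\pi_a$ solve $-\Delta\pi_a=aV(1-\pi_a)$ and vanish at infinity. Set $\kappa(a)=a\int V(1-\pi_a)$ and $\kappa(\infty)=(d-2)|S^{d-1}|$. The macroscopic kernel is
\begin{equation}\label{beta}
\beta(m,n)=\big(D(m)+D(n)\big)\,\ell(m,n)^{d-2}\,\kappa\Big(\frac{\alpha(m,n)}{D(m)+D(n)}\Big),
\end{equation}
with $\alpha=\infty$ in the hard model. The function $\kappa$ is positive, continuous, non-decreasing and at most $\kappa(\infty)$ (Section \ref{scoll}).

\begin{definition}
A path $g_t=f(x,t,dm)\,dx$ is a weak solution of \eqref{smol} on $[0,T)$ if $\beta(m,n)f(x,t,dm)f(x,t,dn)\,dx\,dt$ is a finite measure on this time interval and, for every smooth $J$ of compact support in $\R^d\times(0,\infty)\times[0,T)$,
\begin{align*}
&\iint J(x,m,0)h\,dx\,d\nu+\int_0^T\big\la g_t,(\partial_t+D\Delta)J\big\ra\,dt\\
&\qquad+\frac12\int_0^T\!\!\iiint\beta(m,n)\tilde J\,f(x,t,dm)f(x,t,dn)\,dx\,dt=0,
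\end{align*}
where $\tilde J=J(x,m+n,t)-J(x,m,t)-J(x,n,t)$.
\end{definition}

\head{Hypothesis 1.1.} At least one of the following holds.
\begin{itemize}
\item[(i)] $\fm<\infty$, and $r(m)^{d-2}=o(m)$ as $m\to\infty$.
\item[(ii)] The model is soft, and $\alpha$ and $r$ are bounded.
\end{itemize}

Let $\lambda=\sum_{k\ge1}2^{-k}\nu^{*k}$. Here is the main result.

\begin{theorem}\label{T1}
Assume Hypothesis 1.1. Every limit point of $\cP^\e$ is concentrated on weak solutions of \eqref{smol} on $[0,\infty)$, with kernel \eqref{beta}, for which $f(x,t,\cdot)$ is absolutely continuous with respect to $\lambda$. If $\fm<\infty$, these solutions satisfy $\la g_t,m\ra=\fm$ for almost every $t$.
\end{theorem}

\head{Remarks.}
\begin{itemize}
\item Nothing is assumed about $D$ beyond positivity and continuity. It may oscillate, degenerate or be unbounded at either end of $(0,\infty)$. In case (i) the same is true of $\alpha$.
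\item Case (ii) contains Theorem 1.1 of \cite{YRH}. If $\nu$ has a density then so does $\lambda$. We thus also obtain the absolute continuity in Theorem 1.2 of \cite{YRH}, without the entropy assumption made there.
\end{itemize}

Our second result gives convergence without passing to a subsequence.

\head{Hypothesis 1.2.} The function $\bar D(m)=\sup_{n\ge m}D(n)$ is finite, $r(m)^{2(d-2)}=o(m)$ as $m\to\infty$, and for some $p>d/2$,
\[
\int\big(1+m+\bar D(m)\big)h(\cdot,m)\,\nu(dm)\in L^1\cap L^p(\R^d).
\]

\begin{theorem}\label{T2}
Under Hypothesis 1.2, $g^\e$ converges in probability to a non-random, mass-conserving weak solution of \eqref{smol} on $[0,\infty)$.
\end{theorem}

\head{Remark.} This applies to Smoluchowski's own model, with coagulation on contact, whenever $\int(m^{-1/3}+m)h\,d\nu\in L^1\cap L^p(\R^3)$ for some $p>3/2$. The uniqueness theorems of \cite{HR3,N2} assume bounded data and a monotonicity property of $D$. Ours assumes neither, but it concerns only a class of solutions that contains the limit points (Definition \ref{lifted}).

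\medskip
The third result concerns faster growth of the radius. When $\fm<\infty$, Fatou's lemma gives $\la g_t,m\ra\le\fm$ for limit paths. Let $\Tg$ be the essential supremum of $\{t:\la g_t,m\ra=\fm\}$, taken to be $0$ if this set is null.

\begin{theorem}\label{T3}
Assume $\fm<\infty$. The following hold almost surely under every limit point of $\cP^\e$.
\begin{itemize}
\item[(a)] Whatever $D$, $r$ and $\alpha$ may be, $g$ is a weak solution on $[0,\Tg)$.
\item[(b)] Suppose that the model is hard, or that $\alpha(m,n)\ge c(D(m)+D(n))$ for some $c>0$. If $\int_1^\infty r(m)^{2-d}dm<\infty$, then $\Tg=0$.
\item[(c)] Take the hard model with the centre of mass rule, $r(m)=m^{1/(d-2)}$, $\nu=\delta_1$ and $h=|x|^{-a}\one\{|x|\le1\}$, where $2<a<d$. Then $\Tg=0$, and $g$ is not a weak solution on any interval $[0,T)$, $T>0$.
\end{itemize}
\end{theorem}

Part (b) proves the prediction of \cite{YRH} for all non-zero data of finite mass. It proves the conjecture of \cite{R2} in the sense that mass has been lost by every positive time. A lower bound on $\alpha$ is needed, since otherwise $\beta$ could be bounded. Theorems \ref{T1} and \ref{T3} together give the exact range.

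\begin{cor}
Consider the hard model with the centre of mass rule, any $D$, and $r(m)=m^\chi$ with $\chi\ge0$. The limit points are concentrated on mass-conserving solutions of \eqref{smol} for every initial density of finite mass if and only if $\chi<1/(d-2)$.
\end{cor}

Some questions remain. We do not decide whether {\em bounded} data can gel when $\chi=1/(d-2)$; the corresponding question for the PDE is treated in dimensions one and two in \cite{B}. We do not prove uniqueness outside Hypothesis 1.2, describe the limit after gelation, or treat $d=2$.

Section \ref{sout} reduces Theorem \ref{T1} to five propositions. Section \ref{scorr} contains the correlation bounds. These are used in Section \ref{sdens} to bound the limiting densities and in Section \ref{scoll} to identify the collision term. Section \ref{slarge} controls absorption by large clusters, and Section \ref{spde} derives the equation. Section \ref{sgel} treats mass conservation and gelation, and Section \ref{suniq} uniqueness. Theorem \ref{T3}(c) is proved in the appendix.

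\section{An outline of the proof of the main theorem}\label{sout}

Throughout, $\theta=\e^{d-2}$ and $G$ is the Green function of $-\Delta$. Estimates on the particle system are made conditionally on $N$, and use only $N\le2Z/\theta$.

We first give each particle a second additive characteristic. Choose $n_k\uparrow\infty$ so fast that the sets $E_k=\{h\le n_k,\ n_k^{-1}\le m\le n_k\}$ satisfy $\iint_{E_k^c}h\,dx\,d\nu\le2^{-k}$, and put $\omega=1+\sum_k\one_{E_k^c}$. We use only the following properties. The function $\omega$ takes values in $\mathbb N$, the integral $\iint\omega h\,dx\,d\nu$ is finite, and on each set $\{\omega\le M\}$ the function $h$ is bounded and $m$ stays in a compact subset of $(0,\infty)$.

Label the initial particles $(x_i,m_i)$, $1\le i\le N$, and write $\omega_i=\omega(x_i,m_i)$. A particle present at a later time is a {\em cluster}, that is, a set $A$ of labels. It has mass $m_A=\sum_{i\in A}m_i$, {\em size} $s_A=\sum_{i\in A}\omega_i$ and {\em type} $y_A=(m_A,s_A)$. A cluster of size at most $M$ has at most $M$ constituents. On the other hand,
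\begin{equation}\label{few}
\text{a family of disjoint clusters of size greater than $M$ has at most }M^{-1}\textstyle\sum_i\omega_i\text{ members,}
\end{equation}
and $\theta\sum_i\omega_i\to\iint\omega h\,dx\,d\nu$ in probability.

Let $\cE$ be the closure in $(0,\infty)\times\mathbb N$ of the set of possible types. The sets $\cE_M=\cE\cap\{s\le M\}$ are compact. Let $\Lambda$ be the restriction to $\cE$ of the product of $\lambda$ and counting measure. Note that $\Lambda*\Lambda\ll\Lambda$.

Next we construct the process together with all of its subsystems. Attach an independent standard Brownian motion $W^A$ to each non-empty set $A$ of labels. To each unordered pair of disjoint sets attach an independent exponential variable $\mathbf e_{A,B}$ of mean one, and an independent variable to be used by the placement rule. Fix a total order on these pairs.

By induction on $|A|$ we define a birth time $T_A\in[0,\infty]$ and a path $X_A(t)$, $t\ge T_A$, whose increments are those of $\sqrt{2D(m_A)}\,W^A$. A singleton is born at time $0$ at its initial position. For disjoint $A,B$ let $\zeta_{A,B}$ be the first time $t\ge T_A\vee T_B$ at which, in the hard model, $|X_A-X_B|\le\e\ell(m_A,m_B)$. In the soft model it is the first time at which the coagulation rate, integrated from $T_A\vee T_B$, reaches $\mathbf e_{A,B}$.

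The {\em $S$-system} starts from the partition of a set $S$ into singletons. It repeatedly merges the pair of blocks with the least finite $\zeta$, ties being broken by the fixed order. If it reaches the single block $S$, then $T_S$ is the time of its last merger, and $X_S(T_S)$ is given by the placement rule. Otherwise $T_S=\infty$. A pair that is least among all pairs of blocks is least in any subfamily containing it. This gives the following property.

\head{Consistency.} {\em Suppose that at some stage of the $S$-system a subset $S'$ is a union of blocks. Then the mergers made so far inside $S'$ are the first mergers of the $S'$-system, and the next merger of the $S'$-system comes no earlier than that of the $S$-system.}

\medskip
In particular a block $A$ of any system appears at time $T_A$ at the point $X_A(T_A)$. The $\{1,\dots,N\}$-system is therefore a realization of our model. We write $\Pi_t$ for its partition after all mergers at times up to and including $t$. The paths $X_A$ continue forever, whether or not $A$ belongs to $\Pi_t$. Systems built on disjoint sets of labels are independent.

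We follow three objects. The first is $\hat g^\e_t=\theta\sum_{A\in\Pi_t}\delta_{(X_A(t),y_A)}$, in the analogue of $\cX$ over $\R^d\times\cE$. The second is the collision measure
\[
\Gamma^\e=\frac\theta2\sum_{(A,B)}\delta_{(X_A(\zeta_{A,B}),\,\zeta_{A,B},\,y_A,\,y_B)},
\]
the sum being over ordered pairs that actually merge. Its total mass is at most $2Z$, and we use the vague topology. The third is defined for $M'\ge M$ by
\[
b^\e(M,M',T)=\theta\cdot\#\big\{\text{mergers by time $T$ of a cluster of size $\le M$ with one of size $>M'$}\big\}.
\]

\begin{prop}\label{P1}
The laws of $\hat g^\e$ and of $g^\e$ are tight. For any limit in law $\hat g$, almost surely $\hat g_t=f(x,y,t)\,dx\,\Lambda(dy)$ for almost every $t$, and $f$ is bounded on each set $\R^d\times\cE_M\times[0,T]$.
\end{prop}

Given any sequence $\e\to0$, pass to a subsequence along which these objects converge jointly in law, for all integers $M,M'$ and rational $T$. Call the limits $\hat g$, $\Gamma$ and $b(M,M',T)$. By \eqref{few}, $g^\e$ converges to the marginal $g$ of $\hat g$ obtained by forgetting the size. The quantity $b(M,M',T)$ is non-increasing in $M'$. Define the event
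\[
\cG_T=\Big\{\lim_{M'\to\infty}b(M,M',T)=0\text{ for every }M\Big\}.
\]
From now on $f'=f(x,y',t)$, $D=D(m)$, $D'=D(m')$ and $\beta=\beta(m,m')$, where $y=(m,s)$ and $y'=(m',s')$. Unless indicated otherwise, integrals are over all variables present, with respect to $dx$, $\Lambda(dy)$, $\Lambda(dy')$ and $dt$.

\begin{prop}\label{P2}
Almost surely on $\cG_T$, the restriction of $\Gamma$ to times $t<T$ has density $\frac12\beta ff'$.
\end{prop}

Let $f_0\,dx\,d\Lambda$ be the image of $h\,dx\,d\nu$ under $(x,m)\mapsto(x,m,\omega(x,m))$.

\begin{definition}\label{lifted}
A lifted solution on $[0,T)$ is a function $f\ge0$ with the following properties. It is bounded on $\R^d\times\cE_M\times[0,T']$ for all $M$ and $T'<T$. It satisfies $\int sf(t)\le\int sf_0$ for almost every $t$, and $\int\beta ff'<\infty$. Finally,
\begin{equation}\label{weak}
\int J(\cdot,\cdot,0)f_0+\int f\,(\partial_t+D\Delta)J+\frac12\int\beta ff'\tilde J=0
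\end{equation}
for every $J\in C_c(\R^d\times\cE\times[0,T))$ with continuous derivatives of all orders in $(x,t)$. Here $\tilde J=J(x,y+y',t)-J(x,y,t)-J(x,y',t)$.
\end{definition}

The marginal of a lifted solution is a weak solution of \eqref{smol}. To see this, apply \eqref{weak} to $J(x,m,t)\one\{s\le M\}$ and let $M\to\infty$, using dominated convergence.

\begin{prop}\label{P3}
Almost surely on $\cG_T$, $f$ is a lifted solution on $[0,T)$, and $\int\beta ff'\le4Z$.
\end{prop}

None of these three propositions uses Hypothesis 1.1. It enters in the remaining two.

\begin{prop}\label{P4}
Under Hypothesis 1.1, $\bP(\cG_T)=1$ for every rational $T$.
\end{prop}

\begin{prop}\label{P5}
Under Hypothesis 1.1(i), every lifted solution conserves mass.
\end{prop}

Theorem \ref{T1} follows from Propositions \ref{P1} and \ref{P3}--\ref{P5}, since (ii) together with $\fm<\infty$ implies (i).

\section{Correlation Bounds}\label{scorr}

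Fix $M$ and $T$, and call a set $A$ {\em small} if $s_A\le M$. Constants $C$ may depend on $M$, $T$ and the data of the model, but not on $\e$, on $\delta$ or on labels. Let $I\subset[0,T]$ be a closed interval of length $\delta$, and put $\bar\delta=\delta+\e^2$. Disjoint sets $A,B$ {\em meet in $I$} if $|X_A(u)-X_B(u)|\le\e\ell(m_A,m_B)$ for some $u\in I$ with $u\ge T_A\vee T_B$. This is the case whenever $\zeta_{A,B}\in I$.

Consider a Brownian motion with diffusion coefficient at most $C$. Let $S$ be the union of the balls of radius $C\e$ centred on its path during $I$. Then
\begin{equation}\label{saus}
\big(\bE|S|^2\big)^{1/2}\le C\theta\bar\delta .
\end{equation}
Indeed, $I$ can be cut into at most $\bar\delta/\e^2$ pieces of length at most $\e^2$. By scaling, the volume swept out during each piece has $L^2$ norm at most $C\e^d$.

\begin{theorem}\label{corr}
Let $|A|=k\le M$. There are measures $q_A^{\mathbf m}$ on $[0,T]$, indexed by $\mathbf m=(m_i)_{i\in A}$, such that
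\begin{equation}\label{q}
q_A^{\mathbf m}([0,T])\le C\theta^{k-1},\qquad q_A^{\mathbf m}(I)\le C\theta^{k-1}\bar\delta\quad\text{if }k\ge2,
\end{equation}
and such that, on the event $\{A\text{ small},\,T_A\le T\}$,
\begin{equation}\label{law}
\text{the law of }(\mathbf m,T_A,X_A(T_A))\text{ is at most }C\,\nu^{\otimes k}(d\mathbf m)\,q_A^{\mathbf m}(du)\,dx .
\end{equation}
Moreover $\bP(A\text{ small},\,T_A\in I)\le C\sup_{\mathbf m}q_A^{\mathbf m}(I)$.
\end{theorem}

\noindent{\bf Proof.} If $A$ is small, its constituents have masses in a fixed compact set and start at points where $h\le C$. Put $q_A^{\mathbf m}=0$ if some mass is outside this compact set. Otherwise fix the masses, place one constituent at the origin, and let $q_A^{\mathbf m}(I)$ be the Lebesgue integral of $\bP(T_A\in I)$ over the other $k-1$ initial positions.

Translating all the initial positions leaves $T_A$ unchanged and translates $X_A$. So if all $k$ positions are given Lebesgue measure, then $(T_A,X_A(T_A))$ has law $q_A^{\mathbf m}(du)\,dx$. Bounding each factor $h$ by a constant gives \eqref{law}. Bounding all but one of them gives the last assertion.

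We prove \eqref{q} by induction. For $k=1$ we have $q_A^{\mathbf m}=\delta_0$. If $k\ge2$ and $T_A\in I$, then $A$ is the disjoint union of two sets $B,B'$ that meet in $I$. Let $B$ contain the particle at the origin. Fix the history of $B$, and the birth time and later increments of $B'$. The birth positions of $B'$ for which the two sets meet form a translate of the sausage of the relative motion during $I\cap[T_B\vee T_{B'},\infty)$. This motion is Brownian and independent of the two birth times. Hence, by \eqref{saus},
\[
q_A^{\mathbf m}(I)\le\sum_{B,B'}q_B^{\mathbf m}([0,T])\,q_{B'}^{\mathbf m}([0,T])\,C\theta\bar\delta\le C\theta^{k-1}\bar\delta .
\]
The choice $I=[0,T]$ gives the first bound in \eqref{q}.\qed

The motion after birth is independent of the birth data. So for $t\le T$,
\begin{equation}\label{dens}
\begin{split}
\bP\big(A\text{ small},\,T_A\le t,\,X_A(t)\in dx,\,m_A\in dm\big)&\le C\theta^{|A|-1}dx\,\lambda(dm),\\
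\bP(A\text{ small},\,T_A\le T)&\le C\theta^{|A|-1}.
\end{split}
\end{equation}
We shall often use the fact that there are at most $(2Z/\theta)^k$ sets of $k$ labels, so that
\begin{equation}\label{count}
\theta\sum_{|A|\le M}\theta^{|A|-1}\le C .
\end{equation}

\begin{cor}\label{three}
Let $A,B,B'$ range over disjoint small sets. The expectation of $\theta$ times the number of
\begin{enumerate}
\item pairs $(A,B)$ that meet in $I$ is at most $C\bar\delta$;
\item such pairs, weighted by the oscillation of $X_A$ on $I\cap[T_A,\infty)$, is at most $C\bar\delta\sqrt\delta$;
\item such pairs with $|A|\ge2$ and $T_A\in I$ is at most $C\bar\delta^2$;
\item triples in which $A$ meets both $B$ and $B'$ in $I$ is at most $C\bar\delta^2$.
\end{enumerate}
\end{cor}

\noindent{\bf Proof.} Use \eqref{law} to integrate over the birth position of $B$, and in case 4 over that of $B'$. Each integration contributes a factor $C\theta^{|B|-1}$ (or $C\theta^{|B'|-1}$) times the volume of a sausage. The sausages and the oscillation are determined by the masses, the birth times and Brownian increments independent of the birth data. We may thus bound their contribution by \eqref{saus} and the Cauchy--Schwarz inequality. The remaining factor is the probability that $A$ is small and born by time $T$, or in case 3 born in $I$, and Theorem \ref{corr} bounds it. In case 4, for example, the probability for a given triple is at most
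\[
C\theta^{|A|-1}\,\theta^{|B|-1}\,\theta^{|B'|-1}(\theta\bar\delta)^2=C\theta^{|A|+|B|+|B'|-1}\bar\delta^2 .
\]
Summing over the sets as in \eqref{count} completes the proof.\qed

\section{Bounds on the Macroscopic Densities}\label{sdens}

\noindent{\bf Proof of Proposition \ref{P1}.} Let $J(x,y)$ be smooth and compactly supported. By It\^o's formula, $\la\hat g^\e_t,J\ra$ is the sum of a Lipschitz function of $t$ with bounded constant, a martingale of variance $O(\theta t)$, and a jump part. There are fewer than $N$ mergers, so the jump part has total variation at most $6Z\|J\|_\infty$. By Helly's theorem, $\la\hat g^\e_\cdot,J\ra$ is tight in $L^1[0,T]$. A countable dense family of functions $J$ gives tightness of $\hat g^\e$. The same argument applies to $g^\e$.

Now let $J\ge0$ be continuous with compact support in $\R^d\times\cE_M$, and let $t\le T$. Expand $\la\hat g^\e_t,J\ra^p$ for an integer $p$. Terms with a repeated cluster contribute $O(\theta)$. In the other terms the clusters are disjoint. We may replace each condition $A\in\Pi_t$ by the weaker condition $T_A\le t$, and the factors then become independent. By \eqref{dens} and \eqref{count},
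\[
\bE\la\hat g^\e_t,J\ra^p\le\Big(C\int J\,dx\,d\Lambda\Big)^p+O(\theta),
\]
with $C$ independent of $p$ and $J$. Integrate in $t$, let $\e\to0$, and then let $p\to\infty$. We find that almost surely $\la\hat g_t,J\ra\le C\int J\,dx\,d\Lambda$ for almost every $t\le T$. This holds simultaneously for a countable dense family of functions $J$.\qed

\section{Proof of Proposition \ref{P2}}\label{scoll}

We begin with two particles. By the Feynman--Kac formula, $\pi_a(x)$ is the probability that a diffusion with generator $\Delta$, started at $x$ and killed at rate $aV$, is ever killed. It satisfies $\pi_a=G*\mu_a$, where $\mu_a=aV(1-\pi_a)\,dx$ has mass $\kappa(a)$. Let $\pi_\infty=\min(1,|x|^{2-d})$. Then $\pi_\infty=G*\mu_\infty$, with $\mu_\infty$ uniform on the unit sphere and of mass $\kappa(\infty)$. The function $\pi_a$ is positive, continuous and increasing in $a$, and at most $\pi_\infty$. Since $\kappa(a)=\lim_{|x|\to\infty}\pi_a(x)/G(x)$, this gives the properties of $\kappa$ stated in Section 1.

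Let $\varphi^\e(x)=\varphi^\e(x;m,m')$ be the probability that two isolated particles, of masses $m,m'$ and initial displacement $x$, coagulate by time $\delta$. Let $p_u$ be the kernel of $e^{u\Delta}$, and put
\[
k_\delta(x)=k_\delta(x;m,m')=\frac1\delta\int_0^\delta p_{(D+D')u}(x)\,du .
\]

\begin{lemma}\label{two}
For fixed $\delta$, $\|\theta^{-1}\varphi^\e-\delta\beta k_\delta\|_{L^1}\to0$ as $\e\to0$, uniformly for $m,m'$ in compact sets.
\end{lemma}

\noindent{\bf Proof.} Let $Y$ be the relative motion and $\zeta$ the coagulation time. By scaling, $\pi(x):=\bP_x(\zeta<\infty)=\pi_a(x/\e\ell)$, where $a=\alpha/(D+D')$. Thus $\pi=G*\mu$, where $\mu$ is carried by the ball of radius $\e\ell$ and has mass $\theta\beta/(D+D')$. The Markov property gives
\[
\varphi^\e(x)=\pi(x)-\bE_x\pi(Y_\delta)+\bE_x\big[\pi(Y_\delta);\zeta\le\delta\big].
\]
The first two terms together equal $(D+D')\delta\,k_\delta*\mu$. After division by $\theta$ this converges in $L^1$ to $\delta\beta k_\delta$, with the stated uniformity. By time reversal, the integral of the last term is $\int\pi\varphi^\e$. Now $\int\varphi^\e\le C\theta$ by \eqref{saus}, and $\pi\le CK^{2-d}$ outside the ball of radius $K\e$. Hence $\int\pi\varphi^\e\le C(K\e)^d+CK^{2-d}\theta$ for every $K$, and this integral is $o(\theta)$.\qed

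\noindent{\bf Proof of Proposition \ref{P2}. Step 1.} Let $\Psi(x,t,y,y')$ be continuous, Lipschitz in $(x,t)$, and compactly supported in $\R^d\times[0,T)\times\cE_M^2$. Fix $M'\ge M$, and let $\delta$ be so small that $\Psi=0$ for $t\ge T-2\delta$. In this proof ``small'' refers to $M$, and constants written $C'$ may depend on $M'$. For $t\le T-\delta$, let $S_t$ be the integral of $\Psi$ against $\Gamma^\e$ over times in $(t,t+\delta]$. We compare it with
\[
\bar S_t=\frac\theta2\sum_{A\ne B\in\Pi_t}\Psi(X_A(t),t,y_A,y_B)\,\one\{\zeta_{A,B}\le t+\delta\}.
\]

Consider a pair of small clusters that merges during $(t,t+\delta]$ but is not counted in $\bar S_t$. One of its members was born during this interval. Such pairs fall under case 3 of Corollary \ref{three}.

Consider next a pair $\{A,B\}$ of small clusters that is counted in $\bar S_t$ but does not merge. Look at the first merger after time $t$ that involves either member. It occurs by time $t+\delta$, and joins $A$, say, to a cluster $B'$ disjoint from $A$ and $B$. If $s_{B'}\le M'$, the triple falls under case 4, applied with $M'$ in place of $M$. If $A$ has a second small partner counted in $\bar S_t$, we are again in case 4. Otherwise we charge the pair to the merger of $A$ with $B'$, which is counted by $b^\e(M,M',T)$. No merger is charged twice.

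For the pairs that appear in both sums, the change in the arguments of $\Psi$ is controlled by cases 1 and 2. Therefore
\begin{equation}\label{step1}
|S_t-\bar S_t|\le C\big(b^\e(M,M',t+\delta)-b^\e(M,M',t)\big)+{\rm Err}_t,\qquad\bE\,{\rm Err}_t\le C'\bar\delta\big(\bar\delta+\sqrt\delta\big).
\end{equation}

\noindent{\bf Step 2.} Let $\cF_t$ record the initial data, the Brownian motions up to time $t$, the times $\zeta$ that have occurred by then, and the associated placements. Given $\cF_t$, terms of $\bar S_t$ that share no cluster are independent. Cases 1 and 4 of Corollary \ref{three} thus show that the conditional variance of $\bar S_t$ has expectation $O(\theta)$. The conditional mean is obtained by replacing each indicator by $\varphi^\e(X_A(t)-X_B(t))$.

By \eqref{dens}, \eqref{count} and independence, any kernel $F(x;m,m')\ge0$ satisfies
\begin{equation}\label{pair}
\bE\,\theta^2\sum_{A\ne B\in\Pi_t,\ \rm small}F(X_A(t)-X_B(t);m_A,m_B)\le C\sup_{m,m'}\|F\|_{L^1},
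\end{equation}
the supremum being over masses of small clusters. By Lemma \ref{two}, we may therefore replace $\varphi^\e$ by $\theta\delta\beta k_\delta$. The error tends to zero in $L^1(\bP)$, uniformly in $t$.

\noindent{\bf Step 3.} Integrate over $t$ and divide by $\delta$. The quantity $\delta^{-1}\int S_t\,dt$ differs from $\Gamma^\e(\Psi)$ only through mergers during $[0,\delta]$. By case 1, the expected difference is at most $C\bar\delta$. The first term on the right of \eqref{step1} contributes at most $Cb^\e(M,M',T)$. Define
\[
Q_\delta=\frac12\int\beta\,\Psi(x,t,y,y')\,k_\delta(x-x')\,\hat g_t(dx,dy)\,\hat g_t(dx',dy')\,dt .
\]
With $k_\delta\wedge K$ in place of $k_\delta$, this is a continuous functional of $\hat g$, and its diagonal terms in the particle system are $O(\theta)$. The cost of the truncation vanishes as $K\to\infty$, by \eqref{pair} before the limit and by Proposition \ref{P1} after it. Letting $\e\to0$, we obtain
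\[
\bE\Big(|\Gamma(\Psi)-Q_\delta|-Cb(M,M',T)\Big)^+\le C'\sqrt\delta .
\]
Since $f$ is bounded on $\cE_M$ and $k_\delta$ is an approximate identity, $Q_\delta\to\frac12\int\beta\Psi ff'$ as $\delta\to0$. So, almost surely,
\[
\Big|\Gamma(\Psi)-\frac12\int\beta\Psi ff'\Big|\le Cb(M,M',T),
\]
with $C$ independent of $M'$. On $\cG_T$ we let $M'\to\infty$. A countable dense family of functions $\Psi$ completes the proof.\qed

\section{Absorption by Large Clusters}\label{slarge}

This section proves Proposition \ref{P4}. We fix $M$ and $T$, keep the conventions of Section \ref{scorr}, and write $R(m)=(1+r(m))^{d-2}$. For a set $A$, we refer to the system built on the complement of $A$ as the {\em environment} of $A$. It is independent of $T_A$ and $X_A$. By consistency, as long as $A$ is a cluster of the full system, all the other clusters are blocks of its environment.

\begin{lemma}\label{heavy}
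Assume Hypothesis 1.1(i), and let $L\ge1$. Let $b^\e_L$ be $\theta$ times the number of mergers by time $T$ of a small cluster with a cluster of mass greater than $L$. Then
\[
\bE\Big[b^\e_L\,;\ \theta\sum_im_i\le2\fm\Big]\le C\sup_{m>L}\frac{R(m)}m ,
\]
with $C$ independent of $L$ and $\e$.
\end{lemma}

\noindent{\bf Proof.} Fix $A$ with $|A|=k\le M$. All probabilities and expectations below are restricted to the event
\[
\Big\{A\text{ small},\ T_A\le T,\ \theta\sum_{i\notin A}m_i\le2\fm\Big\},
\]
which is decided by time $T_A$. For $T_A\le t\le T$ put
\[
Y=\theta\sum_Bm_B\,G\big(X_A(t)-X_B(t)\big),
\]
the sum being over the blocks of the environment. We start $Y$ before any merger of the environment at time $T_A$, and call its initial value $Y_0$. When several mergers occur at one instant we include the intermediate values. Let $Y^*$ be the supremum of all these values.

Suppose that in the full system $A$ merges by time $T$ with a cluster of mass $m>L$. At that stage the two are within distance $C\e(1+r(m))$. Since $\theta G(\e x)=G(x)$, it follows that
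\begin{equation}\label{big}
Y^*\ge c\,m/R(m).
\end{equation}

Between mergers of the environment, $Y$ is a non-negative continuous local martingale, because $G$ is harmonic away from the origin and points are polar. Let $\Sigma$ be the sum of the absolute values of its jumps. Optional stopping and Fatou's lemma give
\begin{equation}\label{max}
u\,\bP(Y^*\ge u)\le\bE Y_0+\bE\Sigma\qquad(u>0).
\end{equation}
To bound $\bE Y_0$, condition on the environment and write $G$ as the sum of an integrable function and a bounded one. Apply \eqref{law} to the first and the second line of \eqref{dens} to the other. This gives $\bE Y_0\le C\theta^{k-1}$.

Now suppose that blocks $(x,m)$ and $(x',m')$ of the environment merge at a time $t\le T$, and that the new block is placed at $z$. The jump of $Y$ is at most
\[
\theta m\big|G(X_A(t)-z)-G(X_A(t)-x)\big|+\theta m'\big|G(X_A(t)-z)-G(X_A(t)-x')\big| .
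\]
Given the environment, the law of $X_A(t)$ on $\{A\text{ small},\,T_A\le t\}$ has a density whose $L^1$ and $L^\infty$ norms are at most $C\theta^{k-1}$. Since $|\nabla G|\in L^1+L^\infty$, the average of the jump over $A$ is at most $C\theta^k\big(m|z-x|+m'|z-x'|\big)$. Under either placement rule, the mean of the last bracket is
\[
\frac{2mm'}{m+m'}|x-x'|\le4\e\,(m\wedge m')\,r(m+m').
\]
Put $\gamma=1/(d-2)$. Since $r(m)\le C(1+m^\gamma)$,
\[
(m\wedge m')\,r(m+m')\le C+C(m\wedge m')(m+m')^\gamma\le C+C\big((m+m')^{1+\gamma}-m^{1+\gamma}-m'^{1+\gamma}\big).
\]
The last bracket telescopes when summed over the mergers. As $\e=\theta^\gamma$, we get
\[
\bE\Sigma\le C\theta^{k-1}\,\theta\e\big(N+(2\fm/\theta)^{1+\gamma}\big)\le C\theta^{k-1}.
\]
By \eqref{big} and \eqref{max}, the probability that $A$ takes part in a merger of the stated kind is at most $C\theta^{k-1}\sup_{m>L}R(m)/m$. Sum over $A$ using \eqref{count}.\qed

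\noindent{\bf Proof of Proposition \ref{P4}.} Assume (i). We must still count the mergers of a small cluster with a cluster of size greater than $M'$ and mass at most $L$. Let $0<c_M\le C_M$ bound the masses of small clusters from below and above. The small clusters in these mergers are disjoint, since each is absorbed into a cluster that is not small. Each of them lies in a cluster of size greater than $M'$ and mass at most $L+C_M$. Among all clusters with these two properties that are ever formed, the maximal ones are disjoint, so \eqref{few} bounds their number. Each maximal one contains at most $(L+C_M)/c_M$ of our small clusters.

Combine this count with Lemma \ref{heavy}. Since $b^\e\le2Z$ and $\theta\sum_im_i\to\fm$ in probability, we find
\[
\bE\,b(M,M',T)\le\frac{C(L+1)}{M'}+C\sup_{m>L}\frac{R(m)}m .
\]
Let $M'\to\infty$ and then $L\to\infty$.

Assume (ii). The expected number of mergers is the expected time integral of the coagulation rate. Fix $A$ and $t$, and condition on the environment of $A$. By \eqref{dens} and the boundedness of $\alpha$ and $r$, each block of the environment contributes at most $C\theta^{|A|-1}\theta$ to the expected rate. By \eqref{few}, the expected number of blocks of size greater than $M'$ is at most $C/(\theta M')$. Summing over $A$ gives $\bE\,b^\e(M,M',T)\le C/M'$.\qed

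\section{Deriving the PDE}\label{spde}

\noindent{\bf Proof of Proposition \ref{P3}.} The bound on $\int sf(t)$ follows from Fatou's lemma. The bound $\int\beta ff'\le4Z$ follows from Proposition \ref{P2}, because $\Gamma$ has mass at most $2Z$. Let $J$ be a test function as in \eqref{weak} that vanishes for $s>M$. It\^o's formula gives
\begin{align*}
0={}&\theta\sum_iJ(x_i,y_{\{i\}},0)+\int_0^T\big\la\hat g^\e_t,(\partial_t+D\Delta)J\big\ra\,dt+\mathcal M^\e\\
&+\theta\sum_{\{A,B\}}\big[J(X_{A\cup B},y_A+y_B,\cdot)-J(X_A,y_A,\cdot)-J(X_B,y_B,\cdot)\big](\zeta_{A,B}).
\end{align*}
The last sum is over the pairs that merge, and $\mathcal M^\e$ is the terminal value of a martingale, with variance $O(\theta)$. The first term converges to $\int J(\cdot,\cdot,0)f_0$ by the law of large numbers.

Fix $M'\ge M$. In a merger of two clusters of size at most $M'$, the three positions differ by $O(\e)$. These mergers therefore contribute $\Gamma^\e(\tilde J\,\one\{s,s'\le M'\})+O(\e)$. The other mergers contribute at most $\|J\|_\infty b^\e(M,M',T)$ in absolute value. In the limit, almost surely,
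\[
\Big|\int J(\cdot,\cdot,0)f_0+\int f(\partial_t+D\Delta)J+\Gamma\big(\tilde J\,\one\{s,s'\le M'\}\big)\Big|\le\|J\|_\infty\,b(M,M',T).
\]
On $\cG_T$, apply Proposition \ref{P2} and let $M'\to\infty$. This gives \eqref{weak} for a countable dense family of test functions, and hence for all of them.\qed

\noindent{\bf Proof of Theorem \ref{T3}(a).} Each merger counted by $b^\e(M,M',T)$ moves a mass of at least $c_M$ into clusters of size greater than $M'$, where it remains. Thus, for $t\ge T$,
\[
c_M\,b^\e(M,M',T)\le\theta\sum_im_i-\big\la\hat g^\e_t,m\one\{s\le M'\}\big\ra .
\]
By lower semicontinuity, almost surely $c_Mb(M,M',T)\le\fm-\la\hat g_t,m\one\{s\le M'\}\ra$ for almost every $t\ge T$. If $T<\Tg$, we can choose such a $t$ with $\la g_t,m\ra=\fm$. Letting $M'\to\infty$ shows that $\cG_T$ occurs. By Proposition \ref{P3}, $f$ is a lifted solution on $[0,\Tg)$.\qed

\section{Mass Conservation and Gelation}\label{sgel}

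Let $f$ be a lifted solution on an interval containing $[0,T]$. Because $\Lambda*\Lambda\ll\Lambda$, \eqref{weak} says that for $\Lambda$-almost every $y$ the function $f(\cdot,y,\cdot)$ solves a heat equation with an integrable source. By Duhamel's formula, $f$ has a version that is continuous in $t$ with values in $L^1(\R^d\times\cE)$, and we use this version.

Let $a(y)$ denote either $m$ or $s$, and assume $\int af_0<\infty$. Since $a$ is additive, \eqref{weak} with $J=a\varphi$ gives
\begin{equation}\label{tag}
\Big[\int a\varphi f\Big]_0^t=\int_0^t\!\!\int af\,(\partial_t+D\Delta+\cK)\varphi,\qquad
\cK\varphi(y)=\int\beta f'\big(\varphi(y+y')-\varphi(y)\big)\Lambda(dy').
\end{equation}
By approximation, this holds for every bounded measurable $\varphi$ that vanishes for large $s$, has two bounded derivatives in $x$, and has $\partial_t\varphi\in L^1_tL^\infty_{x,y}$. Define functions of $(x,t)$ by
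\[
\rho_M=\int_{s\le M}af\,d\Lambda,\qquad j_M=\int_{s\le M}Daf\,d\Lambda,\qquad F_M=\iint_{s\le M<s+s'}a\beta ff'\,d\Lambda\,d\Lambda .
\]
They are non-negative and integrable, and the first two are bounded. By \eqref{tag}, $\partial_t\rho_M=\Delta j_M-F_M$. In particular $\int\rho_M(t)\,dx$ is non-increasing. The bounded function $U_M=G*\rho_M$ satisfies
\begin{equation}\label{pot}
\partial_tU_M=-j_M-G*F_M,\qquad(\partial_t+D(m)\Delta)U_M=-e_M-G*F_M,
\end{equation}
where $e_M=j_M+D(m)\rho_M$. Let $\rho,j,U,e$ be the increasing limits as $M\to\infty$. Thus $\int\rho(t)\,dx$ is non-increasing, and
\[
e(x,m,t)=\int(D+D')\,a(y')f'\,\Lambda(dy'),\qquad U(t)+\int_{t'}^tj\le U(t')\le U(0)\quad(t'\le t).
\]
The function $U(0)$ is finite almost everywhere.

Apply \eqref{tag} with $\varphi=U_{M'}\one\{s\le M\}$, mollified in $x$. Here $\cK\varphi\le0$. Removing the mollifier and letting $M'\to\infty$, we obtain
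\begin{equation}\label{dual}
\int_0^T\!\!\int_{s\le M}afe\le\int\rho_M(0)\,U(0)\,dx=\int U_M(0)\,\rho(0)\,dx<\infty .
\end{equation}
The first inequality also holds, with the same proof, when $U$ and $e$ come from a second lifted solution.

In the rest of this section $a=m$. Let $\Phi\in C^2(\R)$ be convex, with $\Phi=0$ on $(-\infty,0]$ and $0<\Phi'\le1$ on $(0,\infty)$.

\begin{lemma}\label{sub}
Let $\Xi=\gamma U(x,t)-H(x)+\psi(m)$, where $\gamma\in\R$, $H$ is the Newtonian potential of a finite non-negative measure, and $\psi$ is continuous and bounded above. If $\gamma>0$, assume that mass is conserved on $[0,T]$ and that $\gamma U(0)-H$ is bounded above. Then for every $M$ and $t\le T$,
\[
\Big[\int_{s\le M}m\Phi(\Xi)f\Big]_0^t\ge\int_0^t\!\!\int_{s\le M}mf\big\{\cK\Phi(\Xi)-\gamma\Phi'(\Xi)e\big\}-{\rm Err}_M ,
\]
where
\[
{\rm Err}_M=\int_0^t\!\!\int_{s\le M<s+s'}m\beta ff'\,\Phi\big(\Xi(x,m+m',\cdot)\big).
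\]
\end{lemma}

\noindent{\bf Proof.} Let $\xi$ be a mollifier in $x$, and put $\Xi'=(\gamma U_{M'}-H)*\xi+\psi$. This function is bounded above, uniformly in $M'$ and $\xi$. From $\Phi''\ge0$, $\Delta H\le0$ and \eqref{pot},
\[
(\partial_t+D\Delta)\Phi(\Xi')\ge-\gamma\,\Phi'(\Xi')\,\big[(e_{M'}+G*F_{M'})*\xi\big].
\]
Apply \eqref{tag} with $\varphi=\Phi(\Xi')\one\{s\le M\}$. The cutoff in $s$ produces the error term. If $\gamma\le0$, the term containing $F_{M'}$ has a favourable sign. If $\gamma>0$, it contributes at most $\gamma\|U_M\|_\infty\|F_{M'}\|_{L^1}$, and by mass conservation
\begin{equation}\label{flux}
\|F_{M'}\|_{L^1(\R^d\times[0,T])}=\int\big(\rho_{M'}(0)-\rho_{M'}(T)\big)dx\longrightarrow0 .
\end{equation}
Now remove the mollifier, which is possible because $e_{M'}$ is bounded when $s\le M$. Then let $M'\to\infty$. Dominated convergence applies, by \eqref{dual} and $\int\beta ff'<\infty$.\qed

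\noindent{\bf Proof of Proposition \ref{P5}.} Take $\gamma=-1/K$, $H=0$ and $\psi(m)=\min(1,L/m)$. We have
\[
\psi(m)-\psi(m+m')\le\frac{m'}{m+m'}\one\{m+m'>L\},\qquad\beta\le C(D+D')\,r(m+m')^{d-2}.
\]
Hence $\cK\psi\ge-C\eta_Le$, where $\eta_L=\sup_{m>L}r(m)^{d-2}/m\to0$. By convexity, $\cK\Phi(\Xi)\ge\Phi'(\Xi)\cK\psi$. So the expression in braces in Lemma \ref{sub} is non-negative once $C\eta_L\le1/K$.

Since $\Phi(\Xi)\le\psi$, we have ${\rm Err}_M\le L\int_{s+s'>M}\beta ff'$, which tends to zero as $M\to\infty$. As $\Phi(\Xi)\le1$, it follows that
\[
\int mf(t)\ge\int m\,\Phi\big(\psi(m)-U(0)/K\big)f_0 .
\]
Let $L\to\infty$ and then $K\to\infty$, to get $\int mf(t)\ge\Phi(1)\fm$. We may choose $\Phi(1)$ arbitrarily close to $1$.\qed

\noindent{\bf Proof of Theorem \ref{T3}(b). Step 1.} Suppose that $\Tg>0$, and fix $T\in(0,\Tg)$. By Section \ref{spde}, $f$ is a lifted solution on $[0,\Tg)$. Its mass is non-increasing, and is therefore conserved on $[0,T]$. We derive a contradiction.

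By \eqref{beta}, $\beta\ge c_0(D+D')\ell^{d-2}$ for some $c_0>0$. Define
\[
\psi_0(m)=\frac2{c_0}\int_m^\infty r(u/2)^{2-d}du,\qquad\psi_k(m)=\psi_0(2^km).
\]
For $u\le m+m'$ we have $r(u/2)\le\ell(m,m')$. Hence $\beta\,(\psi_0(m)-\psi_0(m+m'))\ge2(D+D')m'$, that is,
\begin{equation}\label{grow}
\cK(-\psi_0)\ge2e .
\end{equation}
Let $H_K=G*\big(\rho(0)\one\{\rho(0)>K\}\big)$. Then $U(0)-H_K$ is bounded. Put
\[
W(x,t)=U(x,t)-U(x,T)-H_K(x),\qquad\Xi_k=W-\psi_k(m).
\]
Apply Lemma \ref{sub} with $\gamma=1$, $H=U(T)+H_K$, $\psi=-\psi_k$ and $t=T$. Since $\Xi_k\le0$ at time $T$, the left side is non-positive. Since $\Phi(\Xi_k)$ is bounded, ${\rm Err}_M\to0$ by \eqref{flux}. Thus
\begin{equation}\label{key}
\limsup_{M\to\infty}\int_0^T\!\!\int_{s\le M}mf\big\{\cK\Phi(\Xi_k)-\Phi'(\Xi_k)e\big\}\le0 .
\end{equation}

\noindent{\bf Step 2.} We show by induction on $k$ that $W\le\psi_k(m)$ almost everywhere with respect to $f\,dx\,d\Lambda\,dt$ on $[0,T]$. For $k=0$, convexity and \eqref{grow} show that the expression in braces in \eqref{key} is at least $\Phi'(\Xi_0)e\ge0$. Since $e>0$ wherever $f(x,\cdot,t)\ne0$, we get $\Phi'(\Xi_0)=0$ almost everywhere. This is the claim for $k=0$.

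Suppose the claim holds for $k$. Then $\Phi(\Xi_k)=\Phi'(\Xi_k)=0$ almost everywhere, and \eqref{key} reduces to
\[
\int m\beta ff'\,\Phi\big(W-\psi_k(m+m')\big)=0 .
\]
So for almost every $(x,t)$ we have $W\le\psi_k(m+m')$ for $ff'$-almost every pair of types. If $m$ and $m'$ both belong to the set $\{n:\psi_k(2n)<W(x,t)\}$, then $\psi_k(m+m')<W(x,t)$. This set must therefore be null for $f(x,\cdot,t)$, which is the claim for $k+1$.

\noindent{\bf Step 3.} Since $\psi_k\to0$, we have $W\le0$ at almost every $(x,t)$ for which $j(x,t)>0$. At these points
\[
\int_t^Tj(x,u)\,du\le U(x,t)-U(x,T)\le H_K(x).
\]
As $K\to\infty$, $H_K\to0$ almost everywhere. Hence $j(x,t)\int_t^Tj(x,u)\,du=0$ almost everywhere. Integrating in $t$ gives $\big(\int_0^Tj\,dt\big)^2=0$. So $f=0$ on $[0,T]$, contrary to the conservation of the mass $\fm>0$.\qed

\section{Uniqueness}\label{suniq}

\noindent{\bf Proof of Theorem \ref{T2}. Step 1.} Hypothesis 1.2 implies Hypothesis 1.1(i). We may assume $p<\infty$. We make a particular choice of size:
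\[
\omega=\big\lceil1+m+\bar D(m)\big\rceil\Big(1+\sum_k\one_{E_k^c}\Big).
\]
Here $n_k$ is chosen so large that $\int\one_{E_k^c}(2+m+\bar D)h\,d\nu$ has norm at most $2^{-k}$ in $L^1\cap L^p$. This $\omega$ has the properties required in Section \ref{sout}. Moreover $\int\omega h\,d\nu\in L^1\cap L^p$, so its Newtonian potential is bounded. By Theorem \ref{T1} and its proof, it suffices to show that there is at most one lifted solution on $[0,\infty)$.

On $\cE$ we have $m\le s$. If a cluster has mass $m<1/n_k$, then each of its constituents has $\omega_i\ge k\bar D(m)$. Hence $\bar D(m)\le s/k+\bar D(1/n_k)$ on $\cE$, for every $k$, and so $\bar D(m)=o(s)$ as $s\to\infty$. Define
\[
v(m)=\bar D(m)+\sup_{n>0}R(n)\min(1,m/n).
\]
The function $v(m)/m$ is non-increasing, so $v$ is subadditive. The supremum is at least $R(m)$, is bounded near zero, and is $o(\sqrt m)$ at infinity. Since $R$ is bounded near zero and $\bar D$ is bounded near infinity, we have on $\cE$
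\begin{equation}\label{v}
(1+D)R\le Cv,\qquad vR=o(s)\ \text{ as }s\to\infty,\qquad vR\le Cs .
\end{equation}
Also $\beta\le C(D+D')R(m)R(m')$.

\noindent{\bf Step 2.} Let $f$ and $f^*$ be lifted solutions, and put $w=f-f^*$ and $\sigma=f+f^*$. Fix $T$. Form the quantities $U_M$, $e_M$, $U$ and $e$ of Section \ref{sgel} from $\sigma$, with $a=s$. Now $U$ is bounded, and \eqref{dual} gives
\begin{equation}\label{fin}
\int_0^T\!\!\int s\sigma e<\infty .
\end{equation}
In particular $\beta\sigma\sigma'$ is integrable on $[0,T]$.

Let $v_M=v\one\{s\le M\}$, which is subadditive on $\cE$, and let $\varphi=v_M\,{\rm sgn}\,w$. Then
\[
w(y)\big(\varphi(y+y')-\varphi(y)-\varphi(y')\big)\le|w(y)|\big(v_M(y+y')-v_M(y)+v_M(y')\big)\le2|w(y)|\,v(m').
\]
The difference of the two collision terms, tested against $\varphi$, is $\frac12\iint\beta w\sigma'\tilde\varphi\,d\Lambda\,d\Lambda$. Apply Kato's inequality to the heat equation for each $w(\cdot,y,\cdot)$, and integrate against $v_M\,d\Lambda$. In the sense of distributions,
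\begin{equation}\label{kato}
\partial_t\int v_M|w|\,d\Lambda\le\Delta\int Dv_M|w|\,d\Lambda+\iint\beta\,|w|\,v(m')\,\sigma'\,d\Lambda\,d\Lambda .
\end{equation}
Given $\eta>0$, use \eqref{v} to choose $L$ such that $vR\le\eta s$ for $s>L$. Since $\sigma$ is bounded on $\R^d\times\cE_L\times[0,T]$,
\begin{equation}\label{rate}
\int\beta\,v(m')\,\sigma'\,\Lambda(dy')\le CR(m)\big(\eta e+C_L(1+D)\big)\le v(m)\big(C_1\eta\,e+C_L'\big),
\end{equation}
where $C_1$ does not depend on $\eta$.

\noindent{\bf Step 3.} Test \eqref{kato} against $1+U_{M'}$, mollified in $x$, and use \eqref{pot} and \eqref{rate}. Remove the mollifier, and let $M'$ and $M$ tend to infinity. Since $w(0)=0$, we obtain for $t\le T$
\[
\int v|w(t)|+\int_0^t\!\!\int v|w|e\le\big(1+\|U\|_\infty\big)\int_0^t\!\!\int v|w|\big(C_1\eta\,e+C_L'\big).
\]
Every term is finite, by \eqref{fin} and $v\le Cs$. Choose $\eta$ so that $C_1\eta(1+\|U\|_\infty)\le1$. The terms containing $e$ may then be dropped, and Gronwall's inequality gives $w=0$.\qed

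\section{Appendix: An avalanche at the critical exponent}

\noindent{\bf Proof of Theorem \ref{T3}(c).} We show that, with probability tending to one, the mergers at time zero produce a cluster of at least $c/\theta$ particles, for some $c>0$. Every limit path then has $\la g_t,1\ra\le Z-c$ and $\la g_t,m\ra\le\fm-c$ for almost every $t$. This proves the result, because a weak solution converges vaguely to its initial datum as $t\downarrow0$.

Put $\gamma=1/(d-2)\le1$. A cluster $B$ has radius $\varrho_B=\e m_B^\gamma$, so $m_B=\varrho_B^{d-2}/\theta$. We claim that at time zero every constituent of $B$ lies within $K\varrho_B$ of the centre $X_B$, where $K=2/(1-2^{-\gamma})\ge2/\gamma$. Argue by induction, and let masses $m\ge m'$ merge. Their centres are at most $2\e m^\gamma$ apart. A constituent of the lighter cluster is then within
\[
K\e m'^\gamma+2\e m^\gamma\le K\e(m+m')^\gamma
\]
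of the new centre. A constituent of the heavier one is within
\[
K\e m^\gamma+2\e m^\gamma\frac{m'}{m+m'}\le K\e(m+m')^\gamma,
\]
by the concavity of $u\mapsto u^\gamma$. This proves the claim.

Let $K_1=2K+1$ and $\varrho_0=1/(K_1+1)$. With probability tending to one,
\begin{equation}\label{balls}
\begin{array}{l}
\text{whenever $\e\le\varrho\le\varrho_0$ and $|x|\le K_1\varrho$, the ball of radius $\varrho/2$ about $x$}\\
\text{contains at least $c_1\varrho^{d-a}/\theta$ initial particles.}
\end{array}
\end{equation}
Indeed, each such ball lies in the unit ball and contains a dyadic cube of side comparable to $\varrho$, at distance $O(\varrho)$ from the origin. There are $O(\log(1/\e))$ such cubes in all. The expected number of particles in each is at least $c\varrho^{d-a}/\theta\ge c\e^{2-a}$. Since $a>2$, Chebyshev's inequality gives \eqref{balls}.

Assume \eqref{balls}, and consider the clusters of $\Pi_0$. Their balls are disjoint. Some particle starts within $\e/2$ of the origin, and its cluster $B$ satisfies $|X_B|\le K_1\varrho_B$. Among all clusters with this property, let $B$ have the largest radius $\varrho$. It suffices to bound $\varrho$ below by a positive constant, so we may assume $\varrho\le\varrho_0$.

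Let $B'\ne B$ have a constituent within $\varrho/2$ of $X_B$. Then
\[
\varrho<|X_{B'}-X_B|\le\varrho/2+K\varrho_{B'},
\]
so $\varrho_{B'}>\varrho/2K$. If $\varrho_{B'}\ge2\varrho$, then $|X_{B'}|\le(K_1+\frac12)\varrho+K\varrho_{B'}\le K_1\varrho_{B'}$, contrary to the choice of $B$. Hence $\varrho_{B'}<2\varrho$.

These clusters therefore have disjoint balls, of radii comparable to $\varrho$, within distance $O(\varrho)$ of $X_B$. Their number is bounded, and together with $B$ they contain at most $C\varrho^{d-2}/\theta$ particles. By \eqref{balls}, $c_1\varrho^{d-a}\le C\varrho^{d-2}$. Thus $\varrho^{a-2}\ge c_1/C$, as required.\qed

\end{document}
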